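\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{Quasi-progressions in the squares: A solution of a problem of Brown, Erd\H{o}s and Freedman}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Integers $x_1<\cdots<x_k$ form a \emph{quasi-progression of diameter $C$} if all the gaps $x_{i+1}-x_i$ lie in one interval of length $C$. In 1990, Brown, Erd\H{o}s and Freedman asked whether, for some fixed $C$, the squares contain arbitrarily long quasi-progressions of diameter $C$. A negative answer was known to follow from the Bombieri--Lang conjecture. We give a negative answer unconditionally: for $C\ge1$, every quasi-progression of diameter $C$ in the squares has
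\[
 O(C^{12})
\]
terms. A polynomial bound also holds for the $r$th powers, for every fixed $r\ge3$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The letter $p$ always denotes a prime, and logarithms are natural. A \emph{square}, or an \emph{$r$th power}, means that power of a positive integer. We write $f\ll g$ or $f=O(g)$ if $|f|$ is at most a constant multiple of $g$. A set in the plane \emph{lies on a curve of degree at most $n$} if some nonzero polynomial in $\Q[u,v]$ of total degree at most $n$ vanishes on it.

Let $C\ge0$ be an integer. A sequence of integers $x_1<\cdots<x_k$ is a \emph{quasi-progression of diameter $C$} and length $k$ if there is an integer $d$ with
\[
 d\le x_{i+1}-x_i\le d+C\qquad(1\le i<k).
\]
Diameter $0$ gives the arithmetic progressions, such as $1,25,49$. The sequence $1,4,\ldots,k^2$ has gaps $3,5,\ldots,2k-1$, so it is a quasi-progression of diameter $2k-4$.

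Let $q(C)$ be the supremum of the lengths of the quasi-progressions of diameter $C$ that consist of squares. Neither $d$ nor the size of the terms is restricted. Fermat's theorem that no four squares are in arithmetic progression says that $q(0)=3$.

Quasi-progressions were introduced by Brown, Erd\H{o}s and Freedman~\cite{BEF}, who posed the following problem. It is the first of the two questions listed as Erd\H{o}s Problem~782 in~\cite{Bloom}.

\begin{question}[\cite{BEF}]\label{q:BEF}
Is there a constant $C$ such that $q(C)=\infty$?
\end{question}

They showed that a set with arbitrarily long quasi-progressions of fixed diameter contains Hilbert cubes $a+\{0,b_1\}+\cdots+\{0,b_h\}$ of every dimension $h$. Solymosi~\cite{So} conjectured that cubes in the squares have bounded dimension, and Cilleruelo and Granville~\cite{CG} deduced this from the Bombieri--Lang conjecture. Question~\ref{q:BEF} therefore has a negative answer under that conjecture. Unconditionally, Dietmann and Elsholtz~\cite{DE} proved that a cube in the squares up to $N$ has dimension $O(\log\log N)$, a bound that grows with the size of the terms. For further work on progressions and cubes in the squares, see~\cite{BGP,BZ,BEU,BFS}.

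Fermat's theorem does not settle the question. Cassaigne, Currie, Schaeffer and Shallit~\cite{CCSS} constructed an infinite word over $\{0,1,3,4\}$ with no three consecutive blocks of equal length and equal sum. Adding a large $d$ to its letters gives the gaps of arbitrarily long quasi-progressions of diameter $4$ with no four-term arithmetic progression. A direct sieve argument faces a different obstacle, since the terms may be arbitrarily large compared with $k$.

We remove the size of the terms from the problem by recording the accumulated error $x_i-x_1-(i-1)d$ as a second coordinate. The sequence becomes a lattice path in a box that depends only on $k$ and $C$, and $d$ survives only as a coefficient of a linear form. A four-point pattern recurs many times along the path. For most primes, the values of the linear form at its occurrences lie in about one sixteenth of the residue classes. A determinant argument then places these occurrences on a curve of small degree, and such a curve meets the path in too few points.

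The ingredients have well-known antecedents. Our determinant estimate is a planar form of Gallagher's larger sieve~\cite{Ga}. It is close to the two-dimensional larger sieve of Helfgott and Venkatesh~\cite{HV} and to the work of Walsh~\cite{Wa}, and it uses the determinant method of Bombieri and Pila~\cite{BP} in the $p$-adic form due to Heath-Brown~\cite{HB}. Intersecting a sifted set with its translates in order to strengthen a sieve is a device used by Elsholtz~\cite{El} and by Green and Harper~\cite{GH}. Character sums were combined with the larger sieve for cubes in the squares in~\cite{DE}.

Our main result needs the gaps to be close to $d$ only on average.

\begin{theorem}\label{thm:main}
There is an absolute constant $k_0$ such that, for all $k\ge k_0$, all squares $x_1<\cdots<x_k$ and all integers $d$,
\[
 \sum_{i=1}^{k-1}|x_{i+1}-x_i-d|>k^{13/12}.
\]
\end{theorem}

It follows that $q(C)\le\max\{k_0,C^{12}\}$, so the answer to Question~\ref{q:BEF} is no. The proof extends to higher powers.

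\begin{theorem}\label{thm:powers}
For every integer $r\ge3$ there are $\gamma_r>0$ and $k_r$ such that, for all $k\ge k_r$, all $r$th powers $x_1<\cdots<x_k$ and all integers $d$,
\[
 \sum_{i=1}^{k-1}|x_{i+1}-x_i-d|>k^{1+\gamma_r}.
\]
\end{theorem}

Section~\ref{sec:path} sets up the lattice path and proves the planar sieve. Section~\ref{sec:local} finds the recurring pattern and places its occurrences on a curve. Section~\ref{sec:global} counts the points of the path on a curve and deduces both theorems.

\section{The lattice path and a planar larger sieve}\label{sec:path}

Fix a prime $r$; the case of the squares is $r=2$. Let $x_1<\cdots<x_k$ be $r$th powers, let $d$ be an integer, and let $C\ge1$ be a real number such that
\begin{equation}\label{eq:budget}
 \sum_{i=1}^{k-1}|x_{i+1}-x_i-d|\le Ck.
\end{equation}
Define
\[
 s_i=x_i-x_1-(i-1)d,\qquad z_i=(i,s_i),\qquad Z=\{z_1,\ldots,z_k\},
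\]
and let $\varphi$ be the linear form
\[
 \varphi(u,v)=du+v.
\]
Since $s_1=0$ and $s_{i+1}-s_i=x_{i+1}-x_i-d$, we have
\begin{equation}\label{eq:box}
 Z\subseteq[1,k]\times[-Ck,Ck].
\end{equation}
Moreover, $x_i-\varphi(z_i)$ does not depend on $i$, so
\begin{equation}\label{eq:difference}
 x_i-x_j=\varphi(z_i-z_j)\qquad(1\le i,j\le k).
\end{equation}

Let $Q_r(N)$ be the largest number of $r$th powers among $a,a+b,\ldots,a+(N-1)b$, as $a$ and $b$ range over the positive integers. This function controls the collinear points of $Z$.

\begin{lemma}\label{lem:lines}
Let $I\subseteq\{1,\ldots,k\}$ consist of $w$ consecutive integers. Then every line contains at most $Q_r(w)$ of the points $z_i$ with $i\in I$.
\end{lemma}

\begin{proof}
We may assume that the line contains at least two of these points, so that it is not vertical. Let $z_j$ be the one with the smallest index, and let $\mathbf v$ be the primitive integer vector along the line with positive first coordinate. Each of the points in question has the form $z_i=z_j+t\mathbf v$ with $t\in\{0,\ldots,w-1\}$. By \eqref{eq:difference}, $x_i=x_j+t\varphi(\mathbf v)$. As the $x_i$ increase, $\varphi(\mathbf v)>0$. Thus these $x_i$ are distinct $r$th powers among $w$ consecutive terms of an arithmetic progression.
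\end{proof}

The next estimate is our sieve. Its essential feature is that $d$ does not appear in the bound.

\begin{proposition}\label{prop:sieve}
Let $X,Y\ge1$, let $n\ge2$ be an integer, and let $B$ be a set of integer points in $[-X,X]\times[-Y,Y]$. Let $\nu_p$ be the number of residue classes modulo $p$ met by $\varphi(B)$. If $B$ does not lie on a curve of degree at most $n$, then
\[
 \sum_{p\le n}\frac{\log p}{\nu_p}\le\log(XY)+O(1),
\]
where the implied constant is absolute.
\end{proposition}

\begin{proof}
There are $R=(n+1)(n+2)/2$ monomials $u^av^b$ with $a+b\le n$. By the symmetry between $a$, $b$ and $n-a-b$,
\begin{equation}\label{eq:exponents}
 \sum_{a+b\le n}a=\sum_{a+b\le n}b=\frac{nR}{3}.
\end{equation}
Consider the matrix of values of these monomials, with rows indexed by $B$ and columns indexed by the monomials. By hypothesis its columns are linearly independent over $\Q$. Hence some $R$ rows give a nonzero integer determinant $\Delta$. Expanding it and using \eqref{eq:exponents}, we get
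\begin{equation}\label{eq:det-upper}
 \log|\Delta|\le R\log R+\frac{nR}{3}\log(XY).
\end{equation}

Fix a prime $p$ and write $\nu=\nu_p$. Choose integers $c_1,\ldots,c_\nu$ representing the classes met by $\varphi(B)$, and put
\[
 G(T)=\prod_{t=1}^{\nu}(T-c_t),\qquad
 G_b(T)=G(T)^{\lfloor b/\nu\rfloor}\,T^{\,b-\nu\lfloor b/\nu\rfloor}\qquad(b\ge0).
\]
Then $G_b\in\Z[T]$ is monic of degree $b$, and $p^{\lfloor b/\nu\rfloor}$ divides $G_b(\varphi(z))$ for every $z\in B$.

For $a+b\le n$, the polynomial $u^aG_b(du+v)$ equals $u^av^b$ plus an integer combination of monomials of total degree at most $n$ and of degree less than $b$ in $v$. Replacing each $u^av^b$ by $u^aG_b(du+v)$ is therefore a unitriangular change of columns, and it leaves $\Delta$ unchanged. After this change, the column indexed by $(a,b)$ is divisible by $p^{\lfloor b/\nu\rfloor}$. So the exponent of $p$ in $\Delta$ is at least
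\[
 \sum_{a+b\le n}\Bigl\lfloor\frac b\nu\Bigr\rfloor\ge\frac{nR}{3\nu_p}-R.
\]
Multiply by $\log p$, sum over $p\le n$, and compare with \eqref{eq:det-upper}. After division by $nR/3$, this gives
\[
 \sum_{p\le n}\frac{\log p}{\nu_p}
 \le\log(XY)+\frac{3\log R}{n}+\frac3n\sum_{p\le n}\log p .
\]
The second term on the right is bounded, and so is the third, by Chebyshev's estimate.
\end{proof}

\section{The local pattern theorem}\label{sec:local}

We keep the notation of Section~\ref{sec:path}. In this section we assume that
\begin{equation}\label{eq:sparse}
 Q_r(w)/w\to0\qquad(w\to\infty);
\end{equation}
a stronger statement is given in Proposition~\ref{prop:AP}. Fix an integer $m\ge2$ and real numbers $\alpha,\gamma\in(0,1]$ with
\begin{equation}\label{eq:parameters}
 \frac{\alpha r^m}{r-1}>2+\gamma.
\end{equation}
Choose first $\eta>0$, with $1/\eta$ an integer, and then a positive integer $w$, so that
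\begin{equation}\label{eq:eta-w}
 \alpha r^m\Bigl(\frac1{r-1}-m^2\eta\Bigr)>2+\gamma,
 \qquad
 m\Bigl(1+\frac{2Q_r(w)}{\eta}\Bigr)<w.
\end{equation}
The second choice is possible by \eqref{eq:sparse}. Implied constants in this section depend only on $r,m,\alpha,\gamma$, and $k$ is large in terms of these. We assume that $C\le k^\gamma$ and put
\[
 n=\lfloor k^\alpha\rfloor .
\]

For a set $\cP$ of primes, define its \emph{weight} by
\[
 \lambda(\cP)=\sum_{p\in\cP,\ p\le n}\frac{\log p}{p}.
\]
By Mertens' theorem and its version for arithmetic progressions, the set of all primes has weight $\log n+O(1)$, and the set of primes $p\equiv1\pmod r$ has weight $(\log n)/(r-1)+O(1)$.

We begin with the standard count of shifted power residues.

\begin{lemma}\label{lem:weil}
Let $p\equiv1\pmod r$, and let $\delta_1,\ldots,\delta_m$ be distinct elements of $\F_p$. The number of $x\in\F_p$ such that all of $x+\delta_1,\ldots,x+\delta_m$ lie in $\{y^r:y\in\F_p\}$ is at most $p/r^m+2m\sqrt p$.
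\end{lemma}

\begin{proof}
Let $\chi$ be a character of $\F_p^\times$ of order $r$, with $\chi(0)=0$. The function
\[
 \prod_{t=1}^m\bigl(1+\chi(x+\delta_t)+\cdots+\chi(x+\delta_t)^{r-1}\bigr)
\]
is nonnegative, and it equals $r^m$ when every $x+\delta_t$ is a nonzero $r$th power. Expand the product and sum over $x$. The constant term contributes $p$. Each other term is a sum $\sum_x\chi(f(x))$, where $f$ is monic, is not an $r$th power, and has at most $m$ distinct roots. Weil's bound~\cite[Theorem~5.41]{LN} says that such a sum has modulus at most $(m-1)\sqrt p$. Allowing for the $m$ values $x=-\delta_t$, we obtain the upper bound $p/r^m+(m-1)\sqrt p+m$.
\end{proof}

Lemma~\ref{lem:weil} needs distinct shifts, whereas a difference $x_i-x_j$ may be divisible by every prime up to $n$. For $i\ne j$, let $\cP_{ij}$ be the set of primes dividing $x_i-x_j$. Call the pair $\{i,j\}$ \emph{resonant} if
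\[
 \lambda(\cP_{ij})\ge\eta\log n.
\]
The \emph{slope} of the pair is the slope of the line through $z_i$ and $z_j$.

\begin{lemma}\label{lem:slopes}
The resonant pairs have fewer than $2/\eta$ distinct slopes.
\end{lemma}

\begin{proof}
Consider two pairs $\{i,j\}$ and $\{i',j'\}$ with different slopes, and write $z_i-z_j=(a,b)$ and $z_{i'}-z_{j'}=(a',b')$. By \eqref{eq:difference}, every prime in $\cP_{ij}\cap\cP_{i'j'}$ divides
\[
 M=a'(da+b)-a(da'+b')=a'b-ab'.
\]
Here $M\ne0$, and $|M|\le4Ck^2\le4k^3$ by \eqref{eq:box}. Separating the primes up to $\log k$ from the larger ones gives
\[
 \lambda(\cP_{ij}\cap\cP_{i'j'})
 \le\sum_{p\le\log k}\frac{\log p}{p}+\frac{\log|M|}{\log k}
 \le\log\log k+O(1).
\]

Suppose that there are $2/\eta$ resonant pairs with distinct slopes. By the first two terms of inclusion--exclusion, the union of their sets $\cP_{ij}$ has weight at least $2\log n-O(\log\log k)$. For large $k$ this exceeds the weight of the set of all primes, which is impossible.
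\end{proof}

Next we find a pattern that avoids these slopes and occurs many times.

\begin{lemma}\label{lem:pattern}
There are a set $D\subseteq\Z^2$ of $m$ vectors and a set $B\subseteq Z$ such that
\[
 B+D\subseteq Z,\qquad |B|\gg k/C^{m-1},
\]
and, for any two distinct $\mathbf v,\mathbf v'\in D$, the set of primes dividing $\varphi(\mathbf v)-\varphi(\mathbf v')$ has weight less than $\eta\log n$.
\end{lemma}

\begin{proof}
Take $\lfloor k/w\rfloor$ disjoint blocks of $w$ consecutive indices in $\{1,\ldots,k\}$. Call a block $I$ \emph{good} if
\[
 \sum_{i:\ i,i+1\in I}|s_{i+1}-s_i|\le4Cw.
\]
By \eqref{eq:budget}, at most $k/(4w)$ blocks are not good. So at least $k/(2w)$ blocks are good when $k$ is large.

In each good block we choose $m$ distinct indices, one at a time, so that no two form a resonant pair. Suppose that $t<m$ indices have been chosen. By Lemma~\ref{lem:slopes}, the points that form a resonant pair with a chosen point lie on at most $2t/\eta$ lines. By Lemma~\ref{lem:lines}, the number of indices in the block that are already chosen or excluded is at most $t+(2t/\eta)Q_r(w)$. This is less than $w$ by \eqref{eq:eta-w}, so the choice can continue.

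List the chosen indices as $i_1<\cdots<i_m$. Call $z_{i_1}$ the \emph{base} of the block, and call
\[
 \{0,\ z_{i_2}-z_{i_1},\ \ldots,\ z_{i_m}-z_{i_1}\}
\]
its \emph{pattern}. The nonzero vectors of a pattern lie in $[1,w]\times[-4Cw,4Cw]$, so there are at most $(9Cw^2)^{m-1}$ patterns. Let $D$ be a most frequent one, and let $B$ be the set of bases of the good blocks with pattern $D$. Then $B+D\subseteq Z$ and $|B|\gg k/C^{m-1}$. By \eqref{eq:difference}, each difference $\varphi(\mathbf v)-\varphi(\mathbf v')$ in the statement equals $x_i-x_j$ for a pair $\{i,j\}$ that is not resonant.
\end{proof}

The sieve now applies to the set of bases.

\begin{theorem}\label{thm:local}
Assume \eqref{eq:sparse} and \eqref{eq:parameters}. If $k$ is sufficiently large and \eqref{eq:budget} holds with $1\le C\le k^\gamma$, then there is a set $B\subseteq Z$ with
\[
 |B|\gg k^{1-(m-1)\gamma}
\]
that lies on a curve of degree at most $k^\alpha$.
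\end{theorem}

\begin{proof}
Take $B$ and $D$ from Lemma~\ref{lem:pattern}; then $B$ has the required size. Let $\cP$ be the set of primes $p\le n$ with $p\equiv1\pmod r$ for which the $m$ integers $\varphi(\mathbf v)$, $\mathbf v\in D$, are distinct modulo $p$. Since $D$ has fewer than $m^2$ pairs,
\begin{equation}\label{eq:good-primes}
 \lambda(\cP)\ge\Bigl(\frac1{r-1}-m^2\eta\Bigr)\log n-O(1).
\end{equation}

Let $z_i\in B$ and $\mathbf v\in D$. Then $z_i+\mathbf v=z_j$ for some $j$, and $x_i+\varphi(\mathbf v)=x_j$ is an $r$th power. For $p\in\cP$, Lemma~\ref{lem:weil} therefore confines the integers $x_i$ with $z_i\in B$ to at most $p/r^m+2m\sqrt p$ classes modulo $p$. As $x_i-\varphi(z_i)$ is constant, the same bound holds for the number $\nu_p$ of classes met by $\varphi(B)$. Hence
\[
 \frac1{\nu_p}\ge\frac{r^m}{p}-O(p^{-3/2})\qquad(p\in\cP).
\]
Together with \eqref{eq:good-primes} and $\log n=\alpha\log k+O(1)$, this yields
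\begin{equation}\label{eq:sieve-lower}
 \sum_{p\le n}\frac{\log p}{\nu_p}
 \ge r^m\lambda(\cP)-O(1)
 \ge\alpha r^m\Bigl(\frac1{r-1}-m^2\eta\Bigr)\log k-O(1).
\end{equation}

If $B$ did not lie on a curve of degree at most $n$, then Proposition~\ref{prop:sieve}, with $X=k$ and $Y=Ck$, would bound the left side of \eqref{eq:sieve-lower} by $(2+\gamma)\log k+O(1)$. For large $k$ this contradicts the first inequality in \eqref{eq:eta-w}.
\end{proof}

\begin{remark}
For the squares, the unshifted sieve corresponds to $m=1$. Condition \eqref{eq:parameters} would then force $\alpha>1$, and the conclusion would be empty. Each further point of the pattern halves the admissible exponent $\alpha$ and costs a factor of order $C$ in the size of $B$.
\end{remark}

\section{Global counting on curves}\label{sec:global}

It remains to show that a curve of small degree contains few points of $Z$. For its linear components we need a power saving in $Q_r$. The case $r=2$, which is all that Theorem~\ref{thm:main} uses, is a theorem of Bombieri and Zannier~\cite{BZ}. For odd $r$ we include a short proof along the lines of Bombieri, Granville and Pintz~\cite{BGP}, and claim no novelty for it.

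\begin{proposition}\label{prop:AP}
For every $\varepsilon>0$ we have $Q_2(N)\ll_\varepsilon N^{3/5+\varepsilon}$. For every odd prime $r$ there is $\sigma_r<1$ such that $Q_r(N)\ll_r N^{\sigma_r}$.
\end{proposition}

\begin{proof}
Only the second assertion needs proof. We use two results on a smooth projective curve $\Gamma$ over $\Q$ of genus $g\ge2$, whose Jacobian has Mordell--Weil rank $\rho$ over $\Q$. First, $|\Gamma(\Q)|\le c(g)^{1+\rho}$, by Dimitrov, Gao and Habegger~\cite[Theorem~1.1]{DGH}. Second, if $\Gamma$ has good reduction at every prime not dividing the positive integer $L$, then $\rho\ll_g\log(2L)$. This is the standard descent bound for the rank; see Ooe and Top~\cite{OT}.

Put $\ell=2r$. Suppose that $M\ge2\ell$ of the numbers $a+ib$ with $0\le i<N$ are $r$th powers. From the corresponding indices $i$, taken in increasing order, form $\lfloor M/\ell\rfloor\ge M/(2\ell)$ consecutive groups of $\ell$ indices. Set $H=4\ell N/M$. The groups span disjoint intervals, so at most $N/H=M/(4\ell)$ of them have diameter greater than $H$. Consequently there are integers $0=h_1<\cdots<h_\ell\le H$ such that at least
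\[
 \frac{M}{4\ell H^{\ell-1}}
\]
groups have the form $\{i+h_1,\ldots,i+h_\ell\}$.

For each such group, put $X=i+a/b$. Since $r$ divides $\ell$, the number
\[
 \prod_{t=1}^{\ell}(X+h_t)=b^{-\ell}\prod_{t=1}^{\ell}\bigl(a+(i+h_t)b\bigr)
\]
is the $r$th power of a rational number. The groups thus give distinct rational points on the smooth affine curve $Y^r=\prod_t(X+h_t)$. Its smooth projective model has genus $(r-1)^2\ge4$. It has good reduction at every prime not dividing
\[
 L=r\prod_{s<t}(h_t-h_s)\le rH^{\ell^2}.
\]
As $H\ge2$, the two quoted results bound the number of its rational points by $H^{O_r(1)}$. Hence $M\ll_r(N/M)^A$ for some $A=A(r)>0$, and we may take $\sigma_r=A/(A+1)$.
\end{proof}

In particular, \eqref{eq:sparse} holds for every prime $r$.

For the other components we use the following form of the Bombieri--Pila bound, due to Castryck, Cluckers, Dittmann and Nguyen~\cite[Theorem~3]{CCDN}. If $f\in\Q[u,v]$ is irreducible of degree $e$ and $Y\ge1$, then
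\begin{equation}\label{eq:BP}
 \bigl|\{z\in\Z^2\cap[-Y,Y]^2:f(z)=0\}\bigr|\ll e^3Y^{1/e}(\log Y+e),
\end{equation}
with an absolute implied constant.

\begin{proposition}\label{prop:curve}
Suppose that $Q_r(N)\ll N^\sigma$, where $3/5\le\sigma<1$, and that \eqref{eq:budget} holds with $1\le C\le k^{1/10}$. If $B\subseteq Z$ lies on a curve of degree at most $k^\alpha$, where $0<\alpha\le2/15$, then
\[
 |B|\ll k^{\alpha+\sigma}.
\]
The implied constant depends only on the one in the hypothesis.
\end{proposition}

\begin{proof}
Factor the defining polynomial into irreducibles over $\Q$. The degrees of the factors sum to at most $k^\alpha$. It is therefore enough to show that a factor of degree $e$ vanishes at $O(ek^\sigma)$ points of $Z$.

For $e=1$, Lemma~\ref{lem:lines} gives the bound $Q_r(k)\ll k^\sigma$. For $e\ge2$, apply \eqref{eq:BP} with $Y=k^{11/10}$, which is allowed by \eqref{eq:box}. If $2\le e\le5$, the number of points is
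\[
 \ll k^{11/20}\log(2k)\ll k^{3/5}.
\]
If $6\le e\le k^{2/15}$, it is
\[
 \ll e\cdot k^{4/15}\cdot k^{11/60}\cdot k^{2/15}=ek^{7/12}\le ek^{3/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the inequality fails for some large $k$. Then \eqref{eq:budget} holds with $r=2$ and $C=k^{1/12}$. Take
\[
 m=4,\qquad\gamma=\frac1{12},\qquad\alpha=\frac2{15},\qquad\sigma=\frac{61}{100}.
\]
Condition \eqref{eq:parameters} holds, because $32/15>25/12$. By Theorem~\ref{thm:local}, some set $B\subseteq Z$ with $|B|\gg k^{3/4}$ lies on a curve of degree at most $k^{2/15}$. On the other hand, Propositions~\ref{prop:AP} and~\ref{prop:curve} give
\[
 |B|\ll k^{2/15+61/100}=k^{3/4-1/150}.
\]
All the implied constants are absolute, so $k$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:powers}]
An $r$th power is also a $p$th power for each prime $p$ dividing $r$. In view of Theorem~\ref{thm:main}, we may assume that $r$ is an odd prime. By Proposition~\ref{prop:AP}, there is $\sigma\in[3/5,1)$ with $Q_r(N)\ll_r N^\sigma$. Put
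\[
 \alpha=\min\Bigl\{\frac2{15},\frac{1-\sigma}{2}\Bigr\},
\]
choose $m\ge2$ with $\alpha r^m/(r-1)>3$, and put
\[
 \gamma=\min\Bigl\{\frac1{10},\frac{1-\sigma}{2m}\Bigr\}.
\]
Then \eqref{eq:parameters} holds. If \eqref{eq:budget} holds with $C=k^\gamma$ and $k$ is large, Theorem~\ref{thm:local} and Proposition~\ref{prop:curve} give
\[
 k^{1-(m-1)\gamma}\ll_r k^{\alpha+\sigma}.
\]
Since $(m-1)\gamma+\alpha<1-\sigma$, this bounds $k$ in terms of $r$. The theorem follows with $\gamma_r=\gamma$.
\end{proof}

\begin{corollary}\label{cor:q}
For every integer $C\ge1$,
\[
 \Bigl\lfloor\frac C2\Bigr\rfloor+2\le q(C)\le\max\{k_0,C^{12}\}.
\]
In particular, Question~\ref{q:BEF} has a negative answer.
\end{corollary}

\begin{proof}
The first $\lfloor C/2\rfloor+2$ squares give the lower bound. If $k\ge k_0$ squares form a quasi-progression of diameter $C$, then Theorem~\ref{thm:main} gives $(k-1)C>k^{13/12}$, and so $k<C^{12}$.
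\end{proof}

\begin{remark}
We do not determine the exact order of $q(C)$. Nor do we settle the second question in Erd\H{o}s Problem~782, on Hilbert cubes in the squares. Proposition~\ref{prop:sieve} and Lemma~\ref{lem:slopes} use the fact that one coefficient of $\varphi$ equals $1$. For a general cube, all the generators may be divisible by every small prime, and those primes then give no information.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bloom}
T. F. Bloom,
Erd\H{o}s Problem 782,
\url{https://www.erdosproblems.com/782}.

\bibitem{BGP}
E. Bombieri, A. Granville and J. Pintz,
Squares in arithmetic progressions,
\emph{Duke Math. J.} 66 (1992), 369--385.

\bibitem{BP}
E. Bombieri and J. Pila,
The number of integral points on arcs and ovals,
\emph{Duke Math. J.} 59 (1989), 337--357.

\bibitem{BZ}
E. Bombieri and U. Zannier,
A note on squares in arithmetic progressions, II,
\emph{Atti Accad. Naz. Lincei Rend. Lincei (9) Mat. Appl.} 13 (2002), 69--75.

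\bibitem{BEU}
A. Bremner, C. Elsholtz and M. Ulas,
There are infinitely many Hilbert cubes of dimension 3 in the set of squares,
arXiv:2604.05459, 2026.

\bibitem{BEF}
T. C. Brown, P. Erd\H{o}s and A. R. Freedman,
Quasi-progressions and descending waves,
\emph{J. Combin. Theory Ser. A} 53 (1990), 81--95.

\bibitem{BFS}
T. C. Brown, A. R. Freedman and P. J.-S. Shiue,
Progressions of squares,
\emph{Australas. J. Combin.} 27 (2003), 187--192.

\bibitem{CCSS}
J. Cassaigne, J. D. Currie, L. Schaeffer and J. Shallit,
Avoiding three consecutive blocks of the same size and same sum,
\emph{J. ACM} 61 (2014), Article 10.

\bibitem{CCDN}
W. Castryck, R. Cluckers, P. Dittmann and K. H. Nguyen,
The dimension growth conjecture, polynomial in the degree and without logarithmic factors,
\emph{Algebra Number Theory} 14 (2020), 2261--2294.

\bibitem{CG}
J. Cilleruelo and A. Granville,
Lattice points on circles, squares in arithmetic progressions and sumsets of squares,
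in \emph{Additive Combinatorics}, CRM Proc. Lecture Notes 43, Amer. Math. Soc., 2007, 241--262.

\bibitem{DE}
R. Dietmann and C. Elsholtz,
Hilbert cubes in arithmetic sets,
\emph{Rev. Mat. Iberoam.} 31 (2015), 1477--1498.

\bibitem{DGH}
V. Dimitrov, Z. Gao and P. Habegger,
Uniformity in Mordell--Lang for curves,
\emph{Ann. of Math.} 194 (2021), 237--298.

\bibitem{El}
C. Elsholtz,
The inverse Goldbach problem,
\emph{Mathematika} 48 (2001), 151--158.

\bibitem{Ga}
P. X. Gallagher,
A larger sieve,
\emph{Acta Arith.} 18 (1971), 77--81.

\bibitem{GH}
B. Green and A. J. Harper,
Inverse questions for the large sieve,
\emph{Geom. Funct. Anal.} 24 (2014), 1167--1203.

\bibitem{HB}
D. R. Heath-Brown,
The density of rational points on curves and surfaces,
\emph{Ann. of Math.} 155 (2002), 553--598.

\bibitem{HV}
H. A. Helfgott and A. Venkatesh,
How small must ill-distributed sets be?,
in \emph{Analytic Number Theory: Essays in Honour of Klaus Roth}, Cambridge Univ. Press, 2009, 224--234.

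\bibitem{LN}
R. Lidl and H. Niederreiter,
\emph{Finite Fields}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{OT}
T. Ooe and J. Top,
On the Mordell--Weil rank of an abelian variety over a number field,
\emph{J. Pure Appl. Algebra} 58 (1989), 261--265.

\bibitem{So}
J. Solymosi,
Elementary additive combinatorics,
in \emph{Additive Combinatorics}, CRM Proc. Lecture Notes 43, Amer. Math. Soc., 2007, 29--38.

\bibitem{Wa}
M. N. Walsh,
The algebraicity of ill-distributed sets,
\emph{Geom. Funct. Anal.} 24 (2014), 959--967.

\end{thebibliography}
\end{document}
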